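# Exact asymptotics for the probability that a random polynomial has no real zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a polynomial of even degree $n$ whose coefficients are i.i.d., centred and nondegenerate, with a finite moment of some order greater than two. The probability that it has no real zeros is known to be $n^{-3/4+o(1)}$. We prove that it equals $Cn^{-3/4}(1+O(n^{-\varepsilon}))$ with $0<C<\infty$. We also show that, given that the polynomial is positive, its first and last coefficients are asymptotically independent and follow a Doob transform.

## 1. Introduction

Let $\xi,\xi_0,\xi_1,\dots$ be i.i.d. with law $\mu$. We assume throughout that
$$\mathbb E\xi=0,\qquad \mathbb E\xi^2=1,\qquad \mathbb E|\xi|^q<\infty\quad\text{for some }q>2.$$
Put $f_n(x)=\sum_{i=0}^n\xi_ix^i$. For even $n$ let
$$\mathcal P_n=\{\xi_n>0\text{ and }f_n>0\text{ on }\mathbb R\},\qquad p_n=\mathbb P(\mathcal P_n).$$

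### Previous results

For several classical coefficient laws, Littlewood and Offord bounded the probability of having no real zeros by $O(1/\log n)$; see [2] for the history. Poonen and Stoll [9] met this probability in the study of hyperelliptic curves without real points, and conjectured that it decays with a universal exponent. The best results known to me are the following.

* Dembo, Poonen, Shao and Zeitouni [2] proved $p_n=n^{-b+o(1)}$ with a universal $b$, when all moments are finite.
* Poplavskyi and Schehr [10] computed $b=3/4$, and FitzGerald, Tribe and Zaboronski [5] gave a rigorous proof. The paper [5] also gives exact asymptotics for gap probabilities of the *infinite Gaussian power series* on subintervals of $(-1,1)$, using the Pfaffian structure of its zeros.
* Ghosal and Mukherjee [6] proved that the probability of having no real zeros is $n^{-3/4+o(1)}$ under finite variance alone. They also allow regularly varying variances, which Dembo and Mukherjee [3] had treated in the Gaussian case.

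For polynomials, these results determine only the exponent. I know of no earlier result that determines $p_n$ up to a constant factor, for any coefficient law.

### New results

**Theorem 1.** There are $c(\xi)\in(0,\infty)$ and $\varepsilon=\varepsilon(q)>0$ such that, for even $n\to\infty$,
$$p_n=c(\xi)\,n^{-3/4}\big(1+O(n^{-\varepsilon})\big).$$
Consequently, for even $n\to\infty$,
$$\mathbb P(f_n\text{ has no real zeros})=\frac{c(\xi)+c(-\xi)}{1-\mathbb P(\xi=0)^2}\;n^{-3/4}\big(1+O(n^{-\varepsilon})\big).$$

No symmetry or smoothness of $\mu$ is needed. For example, the number of polynomials of even degree $n$ with coefficients $\pm1$ and no real zeros is asymptotic to a positive constant times $2^nn^{-3/4}$.

The constant is the square of the initial value of a harmonic function.

**Theorem 2.** There are functions $V_j:\mathbb R^j\to[0,\infty)$, $j\ge0$, with
$$V_0=\sqrt{c(\xi)},\qquad V_j(z)=\mathbb E\,V_{j+1}(z,\xi)\quad\text{for }\mu^{\otimes j}\text{-a.e. }z,$$
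and with the following property. Let $\mathbf z=(\xi_0,\dots,\xi_{j-1})$ and $\tilde{\mathbf z}=(\xi_n,\dots,\xi_{n-j+1})$. Then for even $n$, uniformly in $j\le\sqrt n$,
$$\mathbb E\,\big|\,n^{3/4}\,\mathbb P(\mathcal P_n\mid \mathbf z,\tilde{\mathbf z})-V_j(\mathbf z)V_j(\tilde{\mathbf z})\big|=O(n^{-\varepsilon}).$$

We do not compute $c(\xi)$ in closed form, and we do not treat $q=2$. The value of the exponent is taken from [5].

### Method

We start from the method of Grama, Lauvergnat and Le Page [8] for affine Markov walks, which builds on Denisov and Wachtel [4]. One first bounds a moment of the killed process by a recursion from time $n$ to time $n^{1-\varepsilon}$. One then keeps the initial part of the path and couples the rest with Brownian motion. The coupling may fail with probability much larger than the probability being studied. This is harmless, because a failure matters only if the initial part has survived. Sections 3 and 5 carry this out at both ends of the polynomial.

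In [8] the remaining Gaussian problem has an explicit solution. Here we use a switching argument instead (Section 6). Two positive polynomials can exchange their ends through convex combinations with an $x$-dependent weight. For a weight built from a Blaschke factor, this exchange is a contraction on the coefficients. An inequality of Cordero-Erausquin and Maurey [1] then shows that it loses no probability. The result is the relation $p_{\lambda\rho n}\,p_n\approx p_{\lambda n}\,p_{\rho n}$, with an error small enough to force an exact power law.

## 2. Notation and tools

Throughout, $N$ is a large parameter and $\Lambda=\log N$. A quantity is *negligible* if it is $O(N^{-A})$ for every $A$, and an event is negligible if its probability is. Constants $c,C$ may depend on $\mu$ and $q$. The letter $\sigma$ ranges over $\{+1,-1\}$.

For even $n$ put $f_n^*(x)=x^nf_n(1/x)$. Then $\mathcal P_n$ is the event that $f_n>0$ and $f_n^*>0$ on $[-1,1]$.

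**Partial summation.** Let $S$ be a bounded function that vanishes before time $j$ and is eventually constant. Then $\int e^{-ut}dS(t)=u\int e^{-ut}S(t)\,dt$ for $u>0$, and this is at most $e^{-uj}\sup|S|$ in absolute value. For a polynomial $Q=\sum c_ix^i$ put
$$\|Q\|=\max_{\sigma,k}\Big|\sum_{i\le k}\sigma^ic_i\Big|.$$
Writing $x=\sigma e^{-u}$, we get
$$|Q(x)|\le\|Q\|\,|x|^j\quad\text{on }[-1,1],\quad\text{if }x^j\text{ divides }Q.\tag{1}$$
Reversing the order of the coefficients at most doubles $\|Q\|$. If the coefficients are at most $N$ consecutive $\xi_i$, the Doob and Marcinkiewicz–Zygmund inequalities give $\mathbb E\|Q\|^q\le CN^{q/2}$.

**Tails.** Let $k\ge\sqrt N$ and $n\le10N$, and let $B$ be a standard Brownian motion. Outside a negligible event,
$$\sup_{u\ge(\log k)^2/k}\ \sum_{i=k}^n|\xi_i|e^{-ui}\le\frac1N,\qquad \sup_{u\ge\Lambda^2/N}\Big|\int_N^\infty e^{-ut}dB_t\Big|\le\frac12.\tag{2}$$
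Indeed, the two suprema are at most $e^{-(\log k)^2}\sum_{i\le n}|\xi_i|$ and $e^{-\Lambda^2}(1+N)\sup_s|B_{N+s}-B_N|/(1+s)$ respectively, and Markov's inequality applies.

**The Gaussian exponent.** By [5], the probability that a power series with i.i.d. standard normal coefficients has no zero in $[-1+2h,1-2h]$ is asymptotic to a positive constant times $h^{3/8}$ as $h\downarrow0$. In the variable $s$ given by $x=\tanh(s/2)$, this series multiplied by $\sqrt{1-x^2}$ is stationary with covariance $\operatorname{sech}((s-s')/2)$.

Put $X(u)=\int_0^\infty e^{-ut}dB_t$. In the variable $s=\log u$, the process $\sqrt{2u}\,X(u)$ has the same covariance. Hence
$$\mathbb P(X>0\text{ on }[u_1,u_2])\asymp(u_1/u_2)^{3/16},\qquad 0<u_1\le u_2.\tag{3}$$

**Shifts.** The Cameron–Martin formula and Hölder's inequality give $\mathbb P(B+\int_0^\cdot h\in E)\le\mathbb P(B\in E)^{1-1/\theta}\exp(\theta\|h\|_{L^2}^2/2)$ for $\theta>1$. Taking $\theta=\sqrt\Lambda$, we obtain, uniformly in $E$ and in $\|h\|_{L^2}\le5$,
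$$\mathbb P\Big(B+\int_0^\cdot h\in E\Big)\le N^{o(1)}\max\{\mathbb P(B\in E),\,1/N\}.\tag{4}$$

**Strong approximation.** Sakhanenko's theorem [11] (see also [7]) couples the first $n$ partial sums of the $\xi_i$ with those of standard normal variables, so that the maximal difference has $q$-th moment at most $Cn$. Fix $0<\gamma\le1/10$ with $(q+1)\gamma<q/2-1$. Apply the theorem separately to even and odd indices, and take the sum and the difference of the two resulting Brownian motions. Markov's inequality gives the following statement, which also holds for standard normal coefficients.

**(SA)** For large $N$ and any integer interval $[j,k)$ of length at most $10N$, the variables $(\xi_i)_{j\le i<k}$ can be coupled with independent standard Brownian motions $B^+,B^-$ so that, with probability at least $1-N^{-\gamma}$,
$$\Big|\sum_{i\in I}\sigma^i\xi_i-\int_IdB^\sigma\Big|\le N^{1/2-\gamma}\quad\text{for both $\sigma$ and all real intervals }I\subset[j,k).$$

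**A four-set inequality.** Theorem 1.6 of [1] contains the following statement. Let $\mathcal A$ be a linear Euclidean contraction of $\mathbb R^d\times\mathbb R^d$ that fixes every point $(x,x)$. Let $F_0,F_1,G_0,G_1\ge0$ be integrable Borel functions with $F_0(x)F_1(y)\le G_0(x')G_1(y')$ whenever $(x',y')=\mathcal A(x,y)$. Then $\int F_0\int F_1\le\int G_0\int G_1$.

Apply this to the map that keeps $x+y$ and replaces $x-y$ by $T(x-y)$, and to indicator functions multiplied by $e^{-|x|^2/2}$. We obtain:

**(FS)** Let $T$ be a linear contraction of $\mathbb R^d$ and $\mathbf G$ the standard Gaussian measure. Suppose Borel sets $S,S',S_1,S_2$ satisfy
$$\frac{x+y}2+T\frac{x-y}2\in S_1,\qquad \frac{x+y}2-T\frac{x-y}2\in S_2\qquad\text{for all }x\in S,\ y\in S'.$$
Then $\mathbf G(S)\mathbf G(S')\le\mathbf G(S_1)\mathbf G(S_2)$.

## 3. A killed second moment

Let $P_k=\sum_{i<k}\xi_ix^i$. We say that $P_k$ *survives* on the event
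$$A_k=\Big\{\sqrt u\,P_k(\sigma e^{-u})\ge-\frac1{\log k}\ \text{ for both }\sigma\text{ and all }\frac{(\log k)^2}k\le u\le1\Big\}.$$

**Lemma 3.** We have $I_k:=\mathbb E[k+\|P_k\|^2;A_k]\le k^{5/8+o(1)}$. In particular, $\mathbb P(A_k)\le k^{-3/8+o(1)}$ and $p_n\le n^{-3/4+o(1)}$.

*Proof.* Let $N$ be a large integer, and put
$$\alpha=\gamma(1-2/q),\qquad m=\lceil N^{1-\alpha}\rceil,\qquad Q=P_N-P_m,\qquad Y=(m+\|P_m\|^2)^{1/2}.$$
Since $1/\Lambda+1/N\le1/\log m$, (2) shows that $A_N\setminus A_m$ is negligible. By Hölder's inequality, its contribution to $I_N$ is negligible too.

Couple the coefficients of $Q$ with $B^\pm$ by (SA), independently of $P_m$. Let $X^\sigma(u)=\int_0^\infty e^{-ut}dB^\sigma_t$. Let $\mathcal C$ be the event that the coupling succeeds and that both Brownian motions satisfy (2) and
$$\sup_{t\le m}|B_t^\sigma|\le\Lambda\sqrt m,\qquad\sup_{t\le N}|B_t^\sigma|\le\Lambda\sqrt N.$$
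Then $\mathbb P(\mathcal C^c)\le2N^{-\gamma}$, so Hölder's inequality gives
$$\mathbb E[N+\|Q\|^2;\mathcal C^c]\le CN^{1-\alpha}\le Cm.\tag{5}$$

On $\mathcal C$ we have $\|Q\|\le3\Lambda\sqrt N$. Partial summation also gives
$$|P_N(\sigma e^{-u})-X^\sigma(u)|\le\|P_m\|+N^{1/2-\gamma}+\Lambda\sqrt m+\tfrac12\le3\Lambda Y\qquad(u\ge\Lambda^2/N).$$
Put $u_1=\Lambda^2/N$ and $u_2=\Lambda^{-4}Y^{-2}$. On $A_N\cap\mathcal C$, both of the independent processes $\sqrt u\,X^\sigma(u)$ are therefore at least $-4/\Lambda$ on $[u_1,u_2]$.

Suppose $u_1\le u_2$. Adding the drift $h(t)=20\Lambda^{-1}t^{-1/2}\mathbf 1_{[1/(2u_2),\,1/u_1]}(t)$ raises $\sqrt u\,X(u)$ by more than $4/\Lambda$ on $[u_1,u_2]$, as one sees by integrating over $[1/(2u),1/u]$ only. Moreover $\|h\|_{L^2}^2=O(1/\Lambda)$. Thus (3) and (4) give
$$\mathbb P(A_N\cap\mathcal C\mid P_m)\le N^{o(1)}(Y^2/N)^{3/8},$$
with a deterministic $o(1)$. This bound is trivial if $u_1>u_2$.

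Combining it with (5) and $Y^2\ge m$, we get
$$\mathbb E[N+\|P_N\|^2;A_N\mid P_m]\le CY^2+N^{5/8+o(1)}Y^{3/4}\le N^{o(1)}(N/m)^{5/8}Y^2.$$
Integration over $A_m$ yields
$$N^{-5/8}I_N\le N^{o(1)}m^{-5/8}I_m+o(1).$$
The number $\omega=\limsup_k\log(1+k^{-5/8}I_k)/\log k$ is finite, because $I_k\le Ck$. The recursion gives $\omega\le(1-\alpha)\omega$, so $\omega=0$.

Finally, by (2), outside a negligible event $\mathcal P_n$ implies that the first $n/2$ coefficients of $f_n$ survive, and that those of $f_n^*$ survive. These two events are independent, which gives the bound on $p_n$. ∎

## 4. A lower bound

The next lemma is essentially known [2, 6], and the use of independent geometric blocks is as in [6]. We include a proof, since we need the bound for a prescribed sign under our moment assumption.

**Lemma 4.** For even $n\to\infty$, $p_n\ge n^{-3/4-o(1)}$.

*Proof.* **Step 1: one Brownian block.** Let $X_K(u)=\int_0^Ke^{-ut}dB_t$ and
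$$\pi_K=\mathbb P\big(X_K(u)+\tfrac12\ge2\sqrt Ke^{-uK}\text{ for all }u\ge0\big).$$
We claim that $\pi_K\ge K^{-3/16-o(1)}$. Put $b=K/(\log K)^2$ and consider three events.

* The event that $X_K\ge-1/2$ on $[1,\infty)$. It holds if $B_t\ge-(1+t)/4$ for all $t$, so it has probability at least $c$.
* The event that $X_K\ge-1/2$ on $[1/b,1]$. By (2) and (3), it has probability at least $cK^{-3/16}$.
* The event that $X_K\ge-\sqrt b$ on $[0,1/b]$. It holds if $\min_{[0,K]}B\ge-\sqrt b$, so it has probability at least $c/\log K$.

The covariances of $X_K$ are nonnegative. By Slepian's inequality, the intersection of the three events has probability at least the product of their probabilities.

The drift $h=e\,b^{-1/2}\mathbf 1_{[0,b]}+2K^{-1/2}\mathbf 1_{[0,K]}$ has $L^2$ norm at most $5$. It raises $X_K(u)$ by at least $\sqrt b\,e^{1-ub}+2\sqrt Ke^{-uK}$, so it maps the intersection into the event defining $\pi_K$. The claim follows from (4) with $N=K$.

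**Step 2: one block of coefficients.** Fix a large integer $K$. Let $k'=(K+1)k$ and $Q_k=P_{k'}-P_k$. Let $E_k$ be the event that
$$Q_k(x)+\sqrt k\,|x|^k\ge\sqrt{k'}\,|x|^{k'}\text{ on }[-1,1],\qquad\|Q_k\|\le K\sqrt k.$$
Write $x=\sigma e^{-u/k}$. By (SA) and Brownian scaling, the two processes $Q_k(x)/(\sqrt k|x|^k)$ are within $o(1)$ of independent copies of $X_K(u)$, uniformly in $u\ge0$, with probability tending to one as $k\to\infty$. The condition on $\|Q_k\|$ fails with probability at most $Ce^{-cK}+o(1)$. Hence $\mathbb P(E_k)\ge\pi_K^2/2$ for all large $k$.

**Step 3: the first coefficients.** Choose points $t_+>0$ and $-t_-<0$ in the support of $\mu$, and an integer $l$ with $(2l-2)t_+\ge t_-$. The polynomial
$$W(x)=t_+(1+x+\dots+x^{2l-2})-t_-x^{2l-1}$$
is at least $t_+/2$ on $[-1,1]$. For $k_0=2lJ$ with $J$ large,
$$W(x)\sum_{i<J}x^{2li}\ge\frac{t_+}2\big(1+(J-1)|x|^{k_0}\big)>\sqrt{k_0}\,|x|^{k_0}\quad\text{on }[-1,1].$$
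This strict inequality persists under small changes of the coefficients. So $P_{k_0}$ satisfies it, with bounded coefficients, with positive probability.

Fix such a $k_0$, large enough for Step 2, and put $k_j=(K+1)^jk_0$. The events $E_{k_i}$ are independent, and their inequalities telescope. Hence there is a constant $R$, independent of $j$, such that with probability at least $c_K(\pi_K^2/2)^j$,
$$P_{k_j}(x)>\sqrt{k_j}\,|x|^{k_j}\text{ on }[-1,1],\qquad\|P_{k_j}\|\le R\sqrt{k_j}.\tag{6}$$

**Step 4: joining the two ends.** Choose $k=k_j$ with $k\le n/3<(K+1)k$. Impose (6) on the first $k$ coefficients of $f_n$ and on those of $f_n^*$.

On the middle coefficients impose, for both $\sigma$, that the sum of $\sigma^i\xi_i$ is at least $-\sqrt k$ over every subinterval of $[k,n-k]$, and at least $2R\sqrt k$ over the whole interval. By (SA), this has probability bounded below for large $n$: it suffices that the two rescaled Brownian motions stay within $1/4$ of the line of slope $2R+1$ up to time $3(K+1)$.

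By partial summation, the middle part of $f_n$ is then at least $-\sqrt k|x|^k+2R\sqrt k|x|^{n-k}$ on $[-1,1]$. By (1), the last $k$ terms contribute at least $-2R\sqrt k|x|^{n-k}$. Together with (6), this gives $f_n>0$ on $[-1,1]$. The same argument applies to $f_n^*$.

Therefore $p_n\ge c_K(\pi_K^2/2)^{2j}$ with $j\le\log n/\log K$, so
$$\liminf_n\frac{\log p_n}{\log n}\ge\frac{2\log(\pi_K^2/2)}{\log K}.$$
Let $K\to\infty$ and use Step 1. ∎

## 5. Replacing the middle coefficients by Gaussians

From now on we fix
$$\beta=\frac\gamma{100},\quad\delta=N^{-\beta},\quad m=\lceil N^{1-60\beta}\rceil,\quad a=N^{1-12\beta},\quad\ell=N^{1-8\beta},\quad M=2\lceil N^{1-4\beta}\rceil.$$
Thus $N^{0.9}\ll m\ll a\ll\ell\ll M\ll N$. Errors will be measured against the function
$$w(x)=\max_{\sqrt N\le t\le N}\sqrt t\,|x|^t,\qquad x\in[-1,1].$$
It is increasing in $|x|$ and satisfies $w(\sigma e^{-u})\le u^{-1/2}$.

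We first show that an error of order $\delta w$ hardly affects positivity, even when $\mu$ is discrete.

**Lemma 5.** Let $n\in[N-4,7N]$ be even. Let $\mathcal P_n^+$ be the event that $f_n+5\delta w>0$ and $f_n^*+5\delta w>0$ on $[-1,1]$. For large $N$,
$$\mathbb P(\mathcal P_n^+\setminus\mathcal P_n)\le\delta\Lambda^2p_n.$$

*Proof.* Let $A$ be a large constant. For even $i\le n$ put
$$\epsilon_i=A\delta\big((i+1)^{-1/2}+(n-i+1)^{-1/2}\big),$$
and put $\epsilon_i=0$ for odd $i$. Independently for each $i$, with probability $\epsilon_i$, replace $\xi_i$ by $\max(\xi_i,\xi_i')$, where $\xi_i'$ is an independent copy. Call the new coefficients $\hat\xi_i$ and the new polynomial $\hat f_n$.

There is $b>0$ with $\mathbb P(\xi'-\xi\ge b)\ge b$. For $t\in[\sqrt N,N]$, the number of $i\le t$ with $\hat\xi_i-\xi_i\ge b$ has mean at least $bA\delta\sqrt t/3$, which is at least a positive power of $N$. Take $A$ large. By Chernoff's bound and a union bound over $\lfloor t\rfloor$, outside a negligible event,
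$$\sum_{i\le \min(t,n)}(\hat\xi_i-\xi_i)\ge5\delta\sqrt t\qquad\text{for all }t\in[\sqrt N,N].$$
Only even coefficients have changed, and none has decreased. So $\hat f_n\ge f_n+5\delta w$ on $[-1,1]$, and likewise for the reversed polynomials. Hence $\mathbb P(\mathcal P_n^+)\le\mathbb P(\hat\xi\in\mathcal P_n)$, up to a negligible term.

The law of $\max(\xi,\xi')$ is at most $2\mu$, so it has a density $1+h$ with respect to $\mu$, where $|h|\le1$ and $\int h\,d\mu=0$. The log-likelihood ratio of the law of $\hat\xi$ with respect to that of $\xi$, evaluated at $\hat\xi$, is at most $\sum_i\epsilon_ih(\hat\xi_i)$. The summands are independent, bounded by $\epsilon_i$, and have means at most $\epsilon_i^2$.

Put $s^2=\sum\epsilon_i^2=O(\delta^2\Lambda)$. By Hoeffding's inequality, the sum exceeds $s^2+s\Lambda$ with probability at most $e^{-\Lambda^2/2}$. Thus
$$\mathbb P(\hat\xi\in\mathcal P_n)\le e^{s^2+s\Lambda}p_n+e^{-\Lambda^2/2}.$$
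Here $s^2+s\Lambda=O(\delta\Lambda^{3/2})$, and Lemma 4 allows us to absorb the negligible terms. ∎

### The hybrid model

Let $\lambda\in[1,2]$, let $d\in[N,3N]$ be even, and put $k=\lceil\lambda m\rceil$. Let $P,\tilde P$ be independent copies of $P_k$. Let $g_m,\dots,g_{d-m}$ be i.i.d. standard normal variables, independent of $P,\tilde P$. With $x_\lambda=\operatorname{sgn}(x)|x|^{1/\lambda}$, define
$$L(x)=\lambda^{-1/2}P(x_\lambda),\qquad U(x)=\sum_{m\le i<M}g_ix^i,\qquad\Gamma(x)=\sum_{i=M}^{d-M}g_ix^i,$$
$$\tilde L(x)=\lambda^{-1/2}\tilde P(x_\lambda),\qquad\tilde U(x)=\sum_{m\le i<M}g_{d-i}x^i,\qquad\Gamma^*(x)=x^d\,\Gamma(1/x).$$
Note that $L,\tilde L,U,\tilde U,\Gamma$ are independent.

For $s\in\{1,2\}$, let $\mathcal H_s(\lambda,d)$ be the event that
$$\|P\|\le\sqrt a,\qquad\|\tilde P\|\le\sqrt a,\qquad\|\Gamma\|\le\Lambda\sqrt N\tag{7}$$
and
$$L+U+\Gamma+s\delta w>0,\qquad\tilde L+\tilde U+\Gamma^*+s\delta w>0\qquad\text{on }[-1,1].$$

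**Proposition 6.** Let $n$ be even with $|n-\lambda d|\le4$. The hybrid model can be coupled with $f_n$ so that $P$ and $\tilde P$ consist of the first $k$ terms of $f_n$ and $f_n^*$ respectively, and
$$\mathbb P\big(\mathcal P_n\,\triangle\,\mathcal H_s(\lambda,d)\big)\le N^{-\beta/2}p_n,\qquad s=1,2.$$
This holds for all large $N$, uniformly in $\lambda,d,n$.

*Proof.* **The coupling.** Write $f_n=P+Q+x^n\tilde P(1/x)$, and put $G=\sum g_ix^i=U+\Gamma+x^d\tilde U(1/x)$. Couple the coefficients of $Q$ with $B^\pm$ by (SA). Apply (SA) again to couple the $g_i$ with the Brownian motions $\lambda^{-1/2}B^\pm_{\lambda t}$. All of this is done independently of $P,\tilde P$.

Let $\mathcal C$ be the event that:

* both couplings succeed;
* $B^\pm$ oscillate by at most $\Lambda$ on every interval of length $20$ in $[0,10N]$;
* $\|U\|,\|\tilde U\|\le\Lambda\sqrt M$ and $\|\Gamma\|\le\Lambda\sqrt N$.

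This event is independent of $(P,\tilde P)$, and $\mathbb P(\mathcal C^c)\le3N^{-\gamma}$. Let $\mathcal G=\mathcal C\cap\{\|P\|,\|\tilde P\|\le\sqrt a\}$.

**On $\mathcal G$.** For $x=\sigma e^{-u}$, the functions $\lambda^{-1/2}Q(x_\lambda)$ and $G(x)$ are the Laplace transforms of two signed measures on $[m,\infty)$. The first has masses $\lambda^{-1/2}\sigma^i\xi_i$ at the points $i/\lambda$. The second has masses $\sigma^ig_i$ at the points $i$.

Up to an error $O(N^{1/2-\gamma})$, each measure gives to an interval $I$ the increment of $\lambda^{-1/2}B^\sigma_{\lambda t}$ over $I\cap[m,d-m]$. Partial summation therefore gives
$$|\lambda^{-1/2}Q(x_\lambda)-G(x)|\le CN^{1/2-\gamma}|x|^m.$$
The same bound holds for the reversed polynomials $x^nQ(1/x)$ and $x^dG(1/x)$. Indeed, reversal maps the two measures by $t\mapsto n/\lambda-t$ and $t\mapsto d-t$, where $|n/\lambda-d|\le4$. It preserves the signs $\sigma^i$, since $n$ and $d$ are even.

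We bound the far ends $x^n\tilde P(1/x)$ and $x^d\tilde U(1/x)$ by (1), and obtain
$$|\lambda^{-1/2}f_n(x_\lambda)-(L+U+\Gamma)(x)|\le CN^{1/2-\gamma}|x|^m+2(\sqrt a+\Lambda\sqrt M)|x|^{N/2}\le\delta w(x).$$
For the last inequality, take $t=m$ and $t=N/2$ in the definition of $w$. The two terms are then $O(N^{-70\beta})\,w$ and $O(\Lambda N^{-2\beta})\,w$. The same estimate compares $f_n^*$ with $\tilde L+\tilde U+\Gamma^*$.

Since $w(x)\le w(x_\lambda)$ and $3\sqrt\lambda<5$, we conclude that
$$\mathcal P_n\cap\mathcal G\ \subset\ \mathcal H_s(\lambda,d)\cap\mathcal G\ \subset\ \mathcal P_n^+.\tag{8}$$

**Off $\mathcal G$.** Outside a negligible event, each of $\mathcal P_n$ and $\mathcal H_s(\lambda,d)$ implies that both $P$ and $\tilde P$ survive. For $\mathcal P_n$ this follows from (2).

For $\mathcal H_s(\lambda,d)$, let $x_\lambda=\sigma e^{-u}$ with $(\log k)^2/k\le u\le1$. Then $|x|^m\le e^{-(\log k)^2/2}$. Outside a negligible event, $|U(x)+\Gamma(x)|\le1/N$ for all such $x$. Also $w(x)\le u^{-1/2}$. Hence $\sqrt u\,P(\sigma e^{-u})\ge-3\delta-2/N\ge-1/\log k$, and similarly for $\tilde P$.

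Now $P$, $\tilde P$ and $\mathcal C$ are independent. By Lemma 3, up to a negligible term,
$$\begin{aligned}\mathbb P\big((\mathcal P_n\cup\mathcal H_s(\lambda,d))\setminus\mathcal G\big)&\le3N^{-\gamma}\,\mathbb P(A_k)^2+2\,\mathbb P(A_k)\,I_k/a\\&\le N^{o(1)}\big(N^{-\gamma}m^{-3/4}+m^{1/4}/a\big)\le N^{-3/4-3\beta+o(1)}.\end{aligned}$$
By Lemma 4 this is at most $N^{-2\beta}p_n$. Together with (8) and Lemma 5, this proves the proposition. ∎

## 6. Switching

For deterministic continuous functions $L,\Gamma$ on $[-1,1]$, define
$$Z_s(L,\Gamma)=\mathbb P\big(L+U+\Gamma+s\delta w>0\text{ on }[-1,1]\big),$$
where $U=\sum_{m\le i<M}g_ix^i$ as before.

**Proposition 7.** Suppose that $|L|,|L'|\le\sqrt a$ and $|\Gamma(x)|,|\Gamma'(x)|\le2\Lambda\sqrt N|x|^M$ on $[-1,1]$. Then
$$Z_1(L,\Gamma)\,Z_1(L',\Gamma')\le Z_2(L,\Gamma')\,Z_2(L',\Gamma)+\text{negligible},$$
uniformly in the four functions.

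*Proof.* **The weight.** Put $r=1-1/\ell$ and
$$\varphi(x)=\frac{r-x^2}{1-rx^2},\qquad\eta(x)=\frac{1+\varphi(x)}2=\frac{1+r}2-\frac{1-r^2}2\sum_{j\ge1}r^{j-1}x^{2j}.$$
Then
$$\eta=\frac{(1+r)(1-x^2)}{2(1-rx^2)},\qquad1-\eta=\frac{(1-r)(1+x^2)}{2(1-rx^2)},\tag{9}$$
so $0\le\eta\le1$ on $[-1,1]$.

Let $\mathcal E$ be the span of $x^m,\dots,x^{M-1}$, with the Euclidean norm $|\cdot|_2$ of the coefficients. The polynomial $U$ is a standard Gaussian vector in $\mathcal E$. Let $\Pi$ truncate a power series to degrees below $M$. The function $\varphi$ is analytic on the closed unit disc and has modulus one on the unit circle. By Parseval's identity, $TD=\Pi(\varphi D)$ defines a contraction of $\mathcal E$.

For $D=\sum D_ix^i\in\mathcal E$ and $j\in\{0,1\}$, put
$$\tau_j(D)=\sum_{i\equiv j\ (\mathrm{mod}\ 2)}r^{(M+j-i)/2-1}D_i.$$
Since $M$ is even, summing the geometric series gives
$$\eta D-\Pi(\eta D)=-\frac{1-r^2}{2(1-rx^2)}\big(\tau_0(D)x^M+\tau_1(D)x^{M+1}\big).\tag{10}$$
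The fraction in (10) is at most $1$ on $[-1,1]$.

**The sets.** Each $\tau_j(U)$ is a centred Gaussian variable with variance at most $\ell$. Hence the set
$$\mathcal T=\{D\in\mathcal E:\ |D|_2\le N,\ |\tau_0(D)|\le\Lambda\sqrt\ell,\ |\tau_1(D)|\le\Lambda\sqrt\ell\}$$
has a complement of negligible Gaussian measure. Let $S$ and $S'$ be the intersections of $\mathcal T$ with the sets defining $Z_1(L,\Gamma)$ and $Z_1(L',\Gamma')$.

Take any $U\in S$ and $U'\in S'$, and put $D=U-U'$. The two points appearing in (FS) are
$$U_1=U'+\Pi(\eta D),\qquad U_2=U-\Pi(\eta D).$$
By (FS), it suffices to prove that on $[-1,1]$
$$L+U_1+\Gamma'>-2\delta w\qquad\text{and}\qquad L'+U_2+\Gamma>-2\delta w.$$
The second inequality is the first with primed and unprimed objects exchanged, so we prove only the first.

Write $F=L+U+\Gamma$, $F'=L'+U'+\Gamma'$ and $F_1=L+U_1+\Gamma'$. We know that $F>-\delta w$ and $F'>-\delta w$. Let $|x|=e^{-u}$.

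**Case $u\ge N^{-1/2}$, including $x=0$.** We have $|U_1-U|_2=|TD-D|_2/2\le2N$. Therefore
$$|F_1-F|(x)\le N^2|x|^m\le N^2e^{-(m-\sqrt N)/\sqrt N}\,|x|^{\sqrt N}\le\delta w(x),$$
and so $F_1(x)>-2\delta w(x)$.

**Case $u\le N^{-1/2}$.** We use the identity
$$F_1=\big[\eta F+(1-\eta)F'\big]+(1-\eta)(L-L')+\eta(\Gamma'-\Gamma)-\big(\eta D-\Pi(\eta D)\big).$$
The term in square brackets is a convex combination of $F$ and $F'$, so it exceeds $-\delta w$. We bound the other three terms.

Taking $t=\min(\ell,1/u)$ in the definition of $w$ gives $w\ge e^{-1}\min(\sqrt\ell,u^{-1/2})$. By (9), $1-\eta\le\min(1,(\ell u)^{-1})\le e\,\ell^{-1/2}w$. Thus
$$(1-\eta)|L-L'|\le C\sqrt{a/\ell}\;w=CN^{-2\beta}w.$$
By (9) again, $\eta\le2\ell u$. Taking $t=M/2$, we get
$$\eta|\Gamma-\Gamma'|\le8\Lambda\sqrt N\,\ell u\,e^{-uM}\le C\Lambda\sqrt N\,\ell M^{-3/2}w\le C\Lambda N^{-2\beta}w.$$
Finally, (10) and the choice $t=M$ give
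$$|\eta D-\Pi(\eta D)|\le4\Lambda\sqrt\ell\,|x|^M\le4\Lambda N^{-2\beta}w.$$
For large $N$ the three errors sum to at most $\delta w$. Hence $F_1>-2\delta w$ in this case too. ∎

## 7. Proofs of the theorems

Put $\varepsilon=\beta/2$. Integrating out the independent polynomials $U$ and $\tilde U$ gives
$$\mathbb P\big(\mathcal H_s(\lambda,d)\mid P,\tilde P,\Gamma\big)=Z_s(L,\Gamma)\,Z_s(\tilde L,\Gamma^*)\,\mathbf 1\{\text{(7) holds}\}.\tag{11}$$
By (1), condition (7) implies that $L,\tilde L,\Gamma,\Gamma^*$ satisfy the hypotheses of Proposition 7. The law of $(L,\tilde L)$ does not depend on $d$, and the law of $(\Gamma,\Gamma^*)$ does not depend on $\lambda$.

### Proof of Theorem 1

Take two independent hybrid models with parameters $(\lambda,d)$ and $(1,d')$. Multiply the two identities (11), apply Proposition 7 once at each end, and take expectations. Since (7) restricts $P$, $\tilde P$ and $\Gamma$ separately, the expectation on the right factorises:
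$$\mathbb P(\mathcal H_1(\lambda,d))\,\mathbb P(\mathcal H_1(1,d'))\le\mathbb P(\mathcal H_2(\lambda,d'))\,\mathbb P(\mathcal H_2(1,d))+\text{negligible}.\tag{12}$$

For real $t$, let $\langle t\rangle=2\lceil t/2\rceil$ and
$$\chi(t)=\log\big(t^{3/4}p_{\langle t\rangle}\big).$$
By Lemmas 3 and 4, $\chi(t)$ is finite for large $t$, and $\chi(t)=o(\log t)$.

Let $\lambda,\rho\in[1,2]$ and $N=t$. Apply (12) with $(d,d')=(\langle t\rangle,\langle\rho t\rangle)$, and again with $d$ and $d'$ exchanged. Evaluate the terms by Proposition 6, using the degrees $\langle t\rangle$, $\langle\lambda t\rangle$, $\langle\rho t\rangle$ and $\langle\lambda\rho t\rangle$. Lemma 4 absorbs the negligible term. We obtain
$$|\chi(\lambda\rho t)-\chi(\lambda t)-\chi(\rho t)+\chi(t)|\le Ct^{-\varepsilon},\tag{13}$$
uniformly in $\lambda,\rho\in[1,2]$.

Put $\Delta_\rho(t)=\chi(\rho t)-\chi(t)$. Then (13) says that $|\Delta_\rho(\lambda t)-\Delta_\rho(t)|\le Ct^{-\varepsilon}$. Summing over dyadic scales shows that $\Delta_\rho(t)$ has a limit $\Delta_\rho(\infty)$, and that $\Delta_\rho(t)=\Delta_\rho(\infty)+O(t^{-\varepsilon})$ uniformly in $\rho$.

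For $\rho>1$ we have $\chi(\rho^jt)/j\to\Delta_\rho(\infty)$ as $j\to\infty$. Since $\chi(t)=o(\log t)$, this limit is zero. Therefore
$$|\chi(\rho t)-\chi(t)|\le Ct^{-\varepsilon}\qquad\text{for all }\rho\in[1,2].$$
A second dyadic summation gives $\chi(t)=\chi(\infty)+O(t^{-\varepsilon})$ with $\chi(\infty)$ finite. This is the first assertion, with $c(\xi)=e^{\chi(\infty)}$.

For the second assertion, decompose according to the true degree and the sign of $f_n$. Write $p_d^-$ for the probability $p_d$ associated with $-\xi$. Then
$$\mathbb P(f_n\text{ has no real zeros})=\sum_{j=0}^{n/2}\mathbb P(\xi=0)^{2j}\,\big(p_{n-2j}+p_{n-2j}^-\big).$$
The weights decay geometrically, so the claim follows from the first assertion applied to $\xi$ and to $-\xi$. ∎

### Proof of Theorem 2

Let $\psi_n^{(j)}(z,\tilde z)$ be the density of $(\mathbf z,\tilde{\mathbf z})$ given $\mathcal P_n$, with respect to $\mu^{\otimes j}\otimes\mu^{\otimes j}$. By the symmetry $f_n\leftrightarrow f_n^*$, its two marginals have the same density $v_n^{(j)}$.

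Take $N=n$, $\lambda=1$, and an even $n'\in[n,2n]$. Then $k=m$. For $d\in\{n,n'\}$, let $h_{d,s}(z,\tilde z)$ be the conditional probability of $\mathcal H_s(1,d)$ given that $P,\tilde P$ have coefficient vectors $z,\tilde z$, divided by $p_d$. Proposition 6 gives
$$\|h_{d,s}-\psi_d^{(m)}\|_{L^1}\le n^{-\varepsilon}.\tag{14}$$

In the product of the two identities (11), apply Proposition 7 at the first end only, and use $Z_1\le Z_2$ at the other end. Averaging over the two polynomials $\Gamma$ gives
$$h_{n,1}(z,\tilde z)\,h_{n',1}(z',\tilde z')\le h_{n',2}(z,\tilde z')\,h_{n,2}(z',\tilde z)+\text{negligible}.$$
Integrate over $z'$ and $\tilde z'$, and use (14). This shows that the positive part of $\psi_n^{(m)}-v_{n'}^{(m)}\otimes v_n^{(m)}$ has integral $O(n^{-\varepsilon})$. Both functions are probability densities, so their $L^1$ distance is $O(n^{-\varepsilon})$.

Taking marginals, we get for all $j\le\sqrt n$
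$$\|\psi_n^{(j)}-v_{n'}^{(j)}\otimes v_n^{(j)}\|_{L^1}=O(n^{-\varepsilon}),\qquad\|v_n^{(j)}-v_{n'}^{(j)}\|_{L^1}=O(n^{-\varepsilon}).$$
By dyadic summation, $v_n^{(j)}$ converges in $L^1(\mu^{\otimes j})$ to a probability density $v^{(j)}$. The error is $O(n^{-\varepsilon})$, uniformly in $j\le\sqrt n$. The relation $v_n^{(j)}(z)=\mathbb E\,v_n^{(j+1)}(z,\xi)$ passes to the limit.

Put $V_j=\sqrt{c(\xi)}\,v^{(j)}$. Since $\mathbb P(\mathcal P_n\mid\mathbf z,\tilde{\mathbf z})=p_n\,\psi_n^{(j)}(\mathbf z,\tilde{\mathbf z})$, Theorem 1 completes the proof. ∎
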